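\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\q}{\mathfrak q}
\newcommand{\lf}{\mathfrak l}
\newcommand{\bs}{\backslash}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The exact spectral gap for thin subgroups]{The exact spectral gap for congruence covers of thin subgroups of $\SO(n,1)$}
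\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Zariski dense geometrically finite subgroup of an arithmetic lattice defined by a quadratic form of signature $(n,1)$, where $n\geq 8$. Let $\delta$ be its critical exponent, and let $\delta^\flat$ be the supremum of the critical exponents of its subgroups which are not Zariski dense. We solve the analogue of Selberg's eigenvalue problem for $\Gamma$ whenever $\delta\geq \frac n2+2$: the optimal asymptotic spectral gap for the congruence covers of $\Gamma\bs\Hn$, of level prime to one auxiliary prime, is exactly $\min(1,\delta-\delta^\flat)$. We also give an explicit gap for all $\delta>\frac n2$.

The proof rests on a structure theorem for irreducible limits of congruence representations of the ambient lattice. It uses Arthur's classification in place of the expansion machinery.
\end{abstract}

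\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical background}
Put $\rho=\frac{n-1}2$. Write an eigenvalue below $\rho^2$ of the Laplacian on a hyperbolic $n$-manifold as $\lambda_s=s(n-1-s)$ with $s>\rho$, and call $s$ its \emph{parameter}. For congruence covers of the modular surface, Selberg \cite{Sel} showed that nonconstant eigenfunctions have $s\leq\frac34$, which is his bound $\lambda\geq\frac3{16}$. He conjectured that they have no parameter above $\frac12$. This remains open, but in higher dimensions the corresponding problem has been solved. For congruence lattices of orthogonal type and $n\geq4$, Bergeron--Clozel \cite{BC} proved $s\leq n-2$, and Burger--Li--Sarnak \cite{BLS} had shown that this value occurs. The optimal gap below the top parameter $n-1$ is therefore $1$.

Now let $\Gamma$ be a \emph{thin} group, that is, a Zariski dense subgroup of infinite index in such a lattice. If $\Gamma$ is geometrically finite with critical exponent $\delta>\rho$, then the top parameter is $\delta$. The \emph{existence} of a gap below $\delta$, uniform over congruence covers, is now well understood through the work of Bourgain--Gamburd--Sarnak \cite{BGS}, Mohammadi--Oh \cite{MO}, Oh--Winter \cite{OW}, Edwards--Oh \cite{EO} and Sarkar \cite{Sar20,Sar26}. These arguments rely on expander graphs obtained from additive combinatorics, and they do not give the size of the gap.

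The known numerical bounds come from counting arguments in the style of Sarnak--Xue \cite{SX}. For $\Gamma<\SL_2(\mathbb Z)$, Gamburd \cite{Gam} excluded new parameters above $\frac56$ at large prime levels. Calder\'on--Magee \cite{CM} treated Schottky groups with $\delta>\frac45$, and Soares \cite{Soa} has a conditional improvement for Hecke covers. In higher dimensions, Magee \cite{Mag} excluded new parameters above
\[
 n-1-\frac{2(n-2)}{n(n+1)}.
\]
This is informative only when $\delta$ is within about $2/n$ of its largest possible value. Lutsko \cite{Lut} has recently bounded the number of exceptional eigenvalues. We are not aware of a determination, or of a conjectural formula, for the optimal gap of a general thin subgroup of $\SO(n,1)$. This paper supplies both when $\delta$ is a little larger than $\frac n2$.

\subsection{Main result}\label{ss:main}
Let $\KK\subset\mathbb R$ be a totally real number field with ring of integers $\OO$. Let $Q$ be a quadratic form on $\OO^{n+1}$ which has signature $(n,1)$ and whose other conjugates are definite. Let $G=\SO_Q(\mathbb R)^\circ$, acting on $\Hn$. As in \cite{Sar20}, we work in the image of the simply connected cover: let $\Lambda<G$ be the lattice of elements of $\SO_Q(\OO)$ with trivial spinor norm.

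Fix an odd prime $\lf$ of $\KK$ with $\KK_\lf=\mathbb Q_\ell$ at which $Q$ is unimodular and split. There are infinitely many such primes, and any one will do. Call an ideal $\q\subset\OO$ \emph{admissible} if it is nonzero and prime to $\lf$. Let $\Lambda(\q)$ be the kernel of reduction modulo $\q$. For $\Gamma<\Lambda$, put $\Gamma_\q=\Gamma\cap\Lambda(\q)$.

\begin{definition}\label{def:sigma}
Let $\sigma(\Gamma)$ be the infimum of the numbers $\sigma>\rho$ for which there is an admissible $\q_0$ with the following property: for every admissible $\q$, every eigenfunction in $L^2(\Gamma_\q\bs\Hn)$ with parameter greater than $\sigma$ is invariant under $\Gamma_{\q_0}$.
\end{definition}

So $\sigma(\Gamma)$ is the highest point at which parameters of new eigenfunctions accumulate, and $\delta-\sigma(\Gamma)$ is the optimal asymptotic spectral gap. Writing $\delta_H$ for the critical exponent of a group $H$, we set $\delta=\delta_\Gamma$ and
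\[
 \delta^\flat=\sup\{\delta_H: H<\Gamma\text{ is not Zariski dense in }\SO_Q\}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq8$, and let $\Gamma<\Lambda$ be Zariski dense and geometrically finite with $\delta>\rho$. Then
\begin{equation}\label{eq:main}
 \max(\delta-1,\delta^\flat)\leq\sigma(\Gamma)\leq\max\Big(\delta-1,\ \delta^\flat,\ \frac\delta2+\frac n4\Big).
\end{equation}
In particular, if $\delta\geq\frac n2+2$, then
\[
 \delta-\sigma(\Gamma)=\min(1,\delta-\delta^\flat).
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item For $\Gamma=\Lambda$ the formula returns the gap $1$ of \cite{BC,BLS}. For all $\delta>\frac n2$, the gap is at least $\min(1,\delta-\delta^\flat,\frac\delta2-\frac n4)$. If $\delta^\flat\geq\frac\delta2+\frac n4$, then $\sigma(\Gamma)=\delta^\flat$.
\item Cusps are allowed, and the levels need not be square-free. Thin groups in the range of the exact formula are plentiful. By Klein combination one can enlarge a lattice of a rational subgroup $\SO(k,1)$, with $\frac n2+3\leq k<n$, to a geometrically finite thin group.
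\item For $4\leq n\leq7$, the same proof gives \eqref{eq:main} with $\delta-\frac12$ in place of $\delta-1$ on the right hand side.
\item The upper bound uses Theorems \ref{thm:BC} and \ref{thm:Arthur}, which rest on Arthur's endoscopic classification \cite{Art}. It inherits the hypotheses of that theory concerning the weighted fundamental lemma; see \cite{Shi}. The lower bound is elementary.
\item The level $\q_0$ is found by a compactness argument and is not effective. We make no claim about the nonspherical spectrum.
\end{enumerate}
\end{remark}

\subsection{Applications}
Poles of the resolvent with real part greater than $\rho$ are parameters of eigenvalues. Thus, for $\delta\geq\frac n2+2$, Theorem \ref{thm:main} locates the optimal half plane which is asymptotically free of new resonances; compare the resonance-free half planes of unspecified width in \cite{OW,Sar20,Sar26}. It also gives the optimal rate of uniform decay for spherical matrix coefficients, with no loss in the level. Let $\{a_t\}$ be the geodesic flow.

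\begin{corollary}
In Theorem \ref{thm:main}, suppose $\delta\geq\frac n2+2$, and put $\eta=\min(1,\delta-\delta^\flat)$. For every $\epsilon>0$ there are $C>0$ and an admissible $\q_0$ such that
\[
 e^{(n-1-\delta)t}\Big|\int_{\Gamma_\q\bs G}\phi(xa_t)\overline{\psi(x)}\,dx\Big|\leq Ce^{-(\eta-\epsilon)t}\|\phi\|_2\|\psi\|_2
\]
for all $t>0$, all admissible $\q\subset\q_0$, and all $\phi,\psi\in L^2(\Gamma_\q\bs\Hn)$ with $\phi$ orthogonal to the $\Gamma_{\q_0}$-invariant functions. The statement is false for any larger $\eta$.
\end{corollary}

\begin{proof}
Let $\varphi_s$ be the spherical function with parameter $s$, so that
\begin{equation}\label{eq:spherical}
 \varphi_s(t)\asymp_s e^{-(n-1-s)t}\qquad\text{for }\rho<s\leq n-1,\ t\geq0.
\end{equation}
By the spectral theorem, the integral is at most $\varphi_{\sigma(\Gamma)+\epsilon}(t)\|\phi\|_2\|\psi\|_2$. For sharpness, take $\phi=\psi$ to be a new eigenfunction with parameter close to $\sigma(\Gamma)$.
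\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
A sequence of new eigenfunctions gives, in the limit, an irreducible unitary representation $\pi$ of the \emph{lattice} $\Lambda$. Automorphic forms say nothing directly about $\pi|_\Gamma$. They do control the conjugation action on Hilbert--Schmidt operators, and hence the squares $|\langle\pi(\gamma)u,u\rangle|^2$. These are nonnegative, so they can be summed over any subset of $\Lambda$. If the Laplacian twisted by this action has no parameter near or above $\frac n2$, then the Cauchy--Schwarz inequality gives the term $\frac\delta2+\frac n4$.

Otherwise the top parameter is an isolated integer $b$, by \cite{BC}. A Perron--Frobenius argument produces a unique eigenfunction $F$ whose values are positive compact operators. We then restrict $\pi$ to the subgroups $\Lambda(\lf^m)$. If it keeps splitting, then compactness of $F$ shows that $\pi$ is induced from a subgroup which is not Zariski dense. This gives the term $\delta^\flat$.

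If it stops splitting, we use the fact that an automorphic form which is far from tempered at infinity is also nontempered at $\lf$. This forces the kernel $\tr(F(x)F(y))$ of an irreducible piece to be invariant under a dense subgroup of $G$. It is then a spherical function, and we obtain \emph{pointwise} decay of the coefficients of $\pi$ at the rate $\frac12(n-1-b)$. A final argument at $\lf$ rules out $b=n-2$, so the rate is at least $1$. This gives the term $\delta-1$.

Several ingredients are borrowed. Tensor powers are a standard way to study matrix coefficients; see \cite{CHH}. Limits of finite dimensional representations are the subject of strong convergence; see \cite{MdlS}. Lemma \ref{lem:PF} is a version of the noncommutative Perron--Frobenius theorem of Gross \cite{Gro}. The tightness in Proposition \ref{pro:reduction} plays the role of the collar lemma of \cite{Gam,Mag}. Lemma \ref{lem:decay} adapts the method of Howe--Tan \cite{HT} to projective representations. The lower bound $\delta^\flat$ follows the principle of \cite{BLS}, and the lower bound $\delta-1$ uses theta series.

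\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up twisted Laplacians and states the automorphic results we use. Section \ref{sec:limit} reduces the upper bound to Theorem \ref{thm:structure}, the structure theorem for limit representations. That theorem is proved in Sections \ref{sec:PF}--\ref{sec:half}. Section \ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}
Fix $o\in\Hn$ with stabilizer $K<G$, and write $|\gamma|=d(o,\gamma o)$. All representations are unitary. We assume $n\geq4$ until Section \ref{sec:half}.

\subsection{Twisted Laplacians}
Let $H<G$ be discrete and let $\pi$ be a representation of $H$. Denote by $L^2(H;\pi)$ the space of functions on $\Hn$ with $f(\gamma x)=\pi(\gamma)f(x)$ for $\gamma\in H$ and $\|f(\cdot)\|\in L^2(H\bs\Hn)$. The heat semigroup acts on it by
\[
 P_tf(x)=\int_{\Hn}p_t(x,y)f(y)\,dy,
\]
where $p_t>0$ is the heat kernel of $\Hn$. We put $P=P_1$. Eigenfunctions are continuous. Let $s(H,\pi)$ be the least $s\geq\rho$ such that the spectrum of the Laplacian on $L^2(H;\pi)$ lies in $[\lambda_s,\infty)$.

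For a point $x$ and a vector $u$, the pre-trace formula reads
\begin{equation}\label{eq:pretrace}
 \sum_{\gamma\in H}p_t(x,\gamma x)\langle\pi(\gamma)u,u\rangle=\int e^{-t\lambda}\,d\mu_{x,u}(\lambda)\qquad(t>0).
\end{equation}
Here $e^{-2\lambda}d\mu_{x,u}$ is the spectral measure of the vector $y\mapsto\sum_\gamma p_1(y,\gamma x)\pi(\gamma)u$, which represents the functional $f\mapsto\langle Pf(x),u\rangle$. These vectors have dense span when $x$ runs over $\Hn$ and $u$ runs over a total set. A unit eigenfunction $f$ contributes an atom of mass at least $|\langle f(x),u\rangle|^2$ to $\mu_{x,u}$. We also use the standard estimate for the Green function:
\begin{equation}\label{eq:green}
 \int_1^\infty e^{t\lambda_\sigma}p_t(x,y)\,dt\asymp_\sigma e^{-\sigma d(x,y)}\qquad(\sigma>\rho).
\end{equation}

\begin{lemma}\label{lem:poincare}
Let $\sigma>\rho$.
\begin{enumerate}
\item If $\sum_{\gamma\in H}|\langle\pi(\gamma)u,u\rangle|e^{-\sigma|\gamma|}<\infty$ for all $u$ in a total set, then $s(H,\pi)\leq\sigma$.
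\item Let $\phi\geq0$ be a pointwise limit on $H$ of functions $\langle\pi_i(\cdot)u_i,u_i\rangle$, where $\|u_i\|\leq1$ and $s(H,\pi_i)\leq\sigma$. Then $\sum_{\gamma\in H}\phi(\gamma)e^{-\sigma'|\gamma|}<\infty$ for all $\sigma'>\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply \eqref{eq:pretrace} by $e^{t\lambda_\sigma}$ and integrate over $t\geq1$. The result is finite by \eqref{eq:green}, so $\mu_{x,u}$ gives no mass to $\{\lambda\leq\lambda_\sigma\}$.

For (2), formula \eqref{eq:pretrace} and dominated convergence give
\[
 \sum_\gamma p_t(o,\gamma o)\phi(\gamma)\leq e^{-(t-1)\lambda_\sigma}\sum_\gamma p_1(o,\gamma o)\qquad(t\geq1).
\]
Multiply by $e^{t\lambda_{\sigma'}}$, integrate, and use \eqref{eq:green}.
\end{proof}

Let $\HS(\pi)\cong\pi\otimes\bar\pi$ denote the conjugation action on Hilbert--Schmidt operators. For a representation $\pi$ of $\Lambda$, put
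\[
 \beta(\pi)=s(\Lambda,\HS(\pi)).
\]
Applying Lemma \ref{lem:poincare}(2) to $u\otimes\bar u$, we get
\begin{equation}\label{eq:square}
 \sum_{\gamma\in\Lambda}|\langle\pi(\gamma)u,u\rangle|^2e^{-\sigma|\gamma|}<\infty\qquad\text{for all $u$ and all }\sigma>\beta(\pi).
\end{equation}
By Lemma \ref{lem:poincare}(1), applied to the vectors $u\otimes\bar v$, it follows that
\begin{equation}\label{eq:subgroup}
 s(H,\HS(\pi))\leq\beta(\pi)\qquad\text{for every }H<\Lambda.
\end{equation}

\subsection{The $S$-arithmetic group}
Let $G_\ell$ be the image of $\Spin_Q(\mathbb Q_\ell)$ in $\SO_Q(\mathbb Q_\ell)$. Put $K_0=G_\ell\cap\SO_Q(\mathbb Z_\ell)$, and let $K_m<K_0$ be the kernel of reduction modulo $\ell^m$. Let $\Lambda_S$ be the group of elements of $\SO_Q(\OO[1/\lf])$ with trivial spinor norm. It is a lattice in $G\times G_\ell$. Put $\Lambda_m=\Lambda_S\cap K_m=\Lambda(\lf^m)$, so that $\Lambda_0=\Lambda$.

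For admissible $\q$, let $\Lambda_S(\q)$ be the kernel of reduction modulo $\q$. By strong approximation for $\Spin_Q$ \cite{PR}, the group $\Lambda_S(\q)$ is dense in $G$ and dense in $G_\ell$, and
\[
 \Lambda_S/\Lambda_S(\q)=\Lambda/\Lambda(\q).
\]
A \emph{congruence representation} is a representation of one of these finite groups. We regard it as a representation of both $\Lambda$ and $\Lambda_S$.

We use three standard properties of $G_\ell$. It has property (T) \cite{Kaz}. A vector which is fixed by a noncompact closed subgroup is fixed by $G_\ell$ \cite{HM}. Every proper open subgroup is compact \cite{Pra}.

Let $\Sigma$ be a representation of $\Lambda_S$, and let $\mathcal I(\Sigma)$ be the space of $K$-fixed vectors in the representation of $G\times G_\ell$ induced from $\Sigma$. Concretely, $\mathcal I(\Sigma)$ is the completion of $\bigcup_mL^2(\Lambda_m;\Sigma)$, where each $\Lambda_m\bs\Hn$ is given total mass $1$. The subspace of $K_m$-fixed vectors is $L^2(\Lambda_m;\Sigma)$. The action of $G_\ell$ commutes with $P_t$, and an element $\gamma\in\Lambda_S\subset G_\ell$ acts by $F\mapsto F^\gamma$, where
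\[
 F^\gamma(x)=\Sigma(\gamma)F(\gamma^{-1}x).
\]

\subsection{Automorphic input}
Put $\theta=\frac n2-\frac1{(n+1)^2+1}$.

\begin{theorem}[Bergeron--Clozel \cite{BC}]\label{thm:BC}
For every congruence subgroup $\Lambda'<G$ of $\SO_Q$, every parameter greater than $\theta$ in the spectrum of $L^2(\Lambda'\bs\Hn)$ is an integer.
\end{theorem}

Such an integer is at least $\frac n2$, and $n-1$ occurs only for constant functions.

\begin{theorem}\label{thm:Arthur}
Let $\Pi$ be a discrete automorphic representation of $\SO_Q$ over $\KK$. There is an Arthur parameter $\psi=\boxplus_i\,\Pi_i\boxtimes[d_i]$, where the $\Pi_i$ are unitary cuspidal representations of general linear groups, with the following properties.
\begin{enumerate}
\item \textup{(Arthur \cite{Art}, Shin \cite{Shi})} At every odd finite place $v$ where $Q$ is unimodular and $\Pi$ is unramified, the Satake eigenvalues of $\Pi_v$ are the numbers $\alpha N(v)^{(d_i-1)/2-j}$. Here $\alpha$ runs over the Satake eigenvalues of $\Pi_{i,v}$, and $0\leq j<d_i$.
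\item \textup{(Ishimoto \cite{Ish} for $n$ even, Chen--Zou \cite{CZ} for $n$ odd)} If all $d_i=1$, then at every place $v$ the Langlands parameter of $\Pi_v$ is $\psi_v$.
\end{enumerate}
\end{theorem}

An irreducible $K_0$-spherical representation of $G_\ell$ is a constituent of an unramified principal series. Define its \emph{exponent} to be the largest coordinate, in absolute value, of the real part of the inducing character. For a constituent of an unramified representation of $\SO_Q(\mathbb Q_\ell)$, this is the largest value of $\log_\ell|\alpha|$ over the Satake eigenvalues $\alpha$. The exponent is continuous on the spectrum of the spherical Hecke algebra, and it vanishes on tempered representations.

The groups $\Lambda(\q)$ and $\Lambda_S(\q)$ are congruence subgroups of $\SO_Q$, of level prime to $\lf$. Indeed, the spinor norm takes finitely many values on $\SO_Q(\OO[1/\lf])$, and each nontrivial value is a nonsquare unit at infinitely many primes.

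\begin{corollary}\label{cor:auto}
Let $\q$ be admissible, and let $f\in L^2(\Lambda(\q)\bs\Hn)$ be a joint eigenfunction of the Laplacian and of the Hecke algebra of $(G_\ell,K_0)$. Suppose its parameter satisfies $\frac n2\leq s<n-1$. Then the associated representation of $G_\ell$ is nontrivial and has exponent at least $\frac12$.
\end{corollary}

\begin{proof}
If the representation were trivial, then $f$ would be invariant under the dense group $\Lambda_S(\q)$, and hence constant.

By the preceding remark, $f$ lifts to the discrete automorphic spectrum of $\SO_Q$. We obtain a representation $\Pi$, unramified at $\lf$, whose restriction to $G\times G_\ell$ contains the representation generated by $f$. The Langlands parameter of $\Pi$ at the noncompact real place contains a character with real exponent $s-\rho\geq\frac12$. Local components of unitary cuspidal representations of general linear groups have real exponents less than $\frac12$ \cite{JS}. So Theorem \ref{thm:Arthur}(2) shows that some $d_i\geq2$.

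The central character of $\Pi_i$ is unitary, so $\Pi_{i,\lf}$ has a Satake eigenvalue of absolute value at least $1$. Now apply Theorem \ref{thm:Arthur}(1).
\end{proof}

\section{Reduction to limit representations}\label{sec:limit}

\begin{definition}
Let $\pi_i$ be pairwise inequivalent irreducible congruence representations, and let $u_i$ be unit vectors such that $\langle\pi_i(\cdot)u_i,u_i\rangle$ converges pointwise on $\Lambda_S$. The cyclic representation $\tau$ of $\Lambda_S$ associated with the limiting positive definite function is called a \emph{limit representation}.
\end{definition}

\begin{lemma}\label{lem:dim}
There are only finitely many irreducible congruence representations of each dimension.
\end{lemma}

\begin{proof}
Otherwise, by compactness of the unitary group, there is a pointwise convergent sequence of pairwise inequivalent ones, say $\pi_i$. The representation $\pi_i\otimes\bar\pi_{i+1}$ has no invariant vector, so Theorem \ref{thm:BC} gives $s(\Lambda,\pi_i\otimes\bar\pi_{i+1})\leq n-2$. The coefficient of the normalized identity matrix tends to the constant function $1$. Lemma \ref{lem:poincare}(2) then gives $\delta_\Lambda\leq n-2$, which is false.
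\end{proof}

\begin{proposition}\label{pro:spectrum}
Let $\tau$ be a limit representation, let $k\geq1$, and put $\Sigma=\HS(\tau^{\otimes k})$.
\begin{enumerate}
\item Every parameter greater than $\theta$ in the spectrum of $L^2(\Lambda;\Sigma)$ is an integer. If $k=1$, it is at most $n-2$.
\item Let $F\in L^2(\Lambda;\Sigma)$ be a nonzero eigenfunction with parameter $b\in(\theta,n-2]$. Then $F\in\mathcal I(\Sigma)$ is not $G_\ell$-invariant, and the representation of $G_\ell$ which it generates is not tempered.
\end{enumerate}
\end{proposition}

\begin{proof}
The representation $\Sigma$ is weakly contained in the sum of the congruence representations $\HS(\pi_i^{\otimes k})$. Induction preserves weak containment \cite{Fel}. Hence the joint spectrum of $P$ and the spherical Hecke algebra on $L^2(\Lambda;\Sigma)$ lies in the closure of the union of their joint spectra on the spaces $L^2(\Lambda(\q)\bs\Hn)$. Theorem \ref{thm:BC} gives the first assertion of (1).

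By Schur's lemma, the invariant vectors of $\HS(\pi_i)$ are the scalars. The projection of $u\otimes\bar v$ onto them has norm at most $\|u\|\|v\|/\sqrt{\dim\pi_i}$, and $\dim\pi_i\to\infty$ by Lemma \ref{lem:dim}. So $\HS(\tau)$ is weakly contained in a sum of congruence representations without invariant vectors. This excludes $n-1$.

In (2), the parameter $b$ is isolated. So each point in the Hecke spectrum of $F$ is a limit of Hecke characters as in Corollary \ref{cor:auto}. Such a limit has exponent at least $\frac12$, so it is not tempered. By property (T), it is not trivial.
\end{proof}

\begin{proposition}\label{pro:reduction}
Let $\Gamma<\Lambda$ be geometrically finite, and let $\sigma'<\sigma(\Gamma)$ with $\sigma'\geq\rho$. There are a limit representation $\tau$ and an irreducible subrepresentation $\pi$ of $\tau|_\Lambda$ such that $s(\Gamma,\pi)>\sigma'$.
\end{proposition}

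\begin{proof}
Fix $\sigma\in(\sigma',\sigma(\Gamma))$. We first claim that infinitely many irreducible congruence representations $\pi_i$ satisfy $s(\Gamma,\pi_i)>\sigma$. If not, all of them are trivial on some $\Lambda(\q_0)$. Let $f\in L^2(\Gamma_\q\bs\Hn)$ be an eigenfunction with parameter greater than $\sigma$. Then
\[
 x\longmapsto\sum_{\gamma\in\Gamma/\Gamma_\q}f(\gamma^{-1}x)\,\mathbf 1_{\gamma\Lambda(\q)}
\]
is an eigenfunction in $L^2(\Gamma;\ell^2(\Lambda/\Lambda(\q)))$. Its values must be fixed by $\Lambda(\q_0)$, so $f$ is invariant under $\Gamma_{\q_0}$. This contradicts $\sigma<\sigma(\Gamma)$.

On a geometrically finite quotient, the essential spectrum lies in $[\rho^2,\infty)$ \cite{LP}. So there are unit eigenfunctions $f_i\in L^2(\Gamma;\pi_i)$ with parameters greater than $\sigma$. The unit vectors $g_i=\|f_i(\cdot)\|\in L^2(\Gamma\bs\Hn)$ satisfy
\[
 \langle Pg_i,g_i\rangle\geq\langle Pf_i,f_i\rangle\geq e^{-\lambda_\sigma}>e^{-\rho^2}.
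\]
The essential norm of $P$ on $L^2(\Gamma\bs\Hn)$ is at most $e^{-\rho^2}$. Therefore $g_i$ does not tend to zero weakly, and so it does not tend to zero locally uniformly. After passing to a subsequence, we find $c>0$ and points $x_i\to x$ with $\|f_i(x_i)\|^2\geq c$.

Consider the self-adjoint elements
\[
 h_t=\sum_{\gamma\in\Gamma}p_t(x,\gamma x)\,\gamma\in\ell^1(\Lambda).
\]
Apply \eqref{eq:pretrace} at $x_i$ with $u=f_i(x_i)/\|f_i(x_i)\|$, and let $i\to\infty$. This gives
\[
 \limsup_i\|\pi_i(h_t)\|\geq ce^{-t\lambda_\sigma}\qquad(t>0).
\]
The function $\limsup_i\|\pi_i(\cdot)\|$ is a $C^*$-seminorm on $\ell^1(\Lambda)$. For each $t$, the corresponding $C^*$-algebra has an irreducible representation $\pi$ which attains the norm of $h_t$. By \eqref{eq:pretrace} again, for $t\geq1$,
\[
 ce^{-t\lambda_\sigma}\leq\|\pi(h_t)\|\leq\|h_1\|_{\ell^1}\,e^{-(t-1)\lambda_{s(\Gamma,\pi)}}.
\]
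Choosing $t$ large, we get $s(\Gamma,\pi)>\sigma'$.

For every $j$, the irreducible representation $\pi$ is weakly contained in $\bigoplus_{i\geq j}\pi_i$. By \cite[3.4.1]{Dix}, a vector state of $\pi$ is a pointwise limit on $\Lambda$ of vector states of a subsequence of the $\pi_i$. Along a further subsequence these converge on $\Lambda_S$. The resulting limit representation contains $\pi$.
\end{proof}

The following structure theorem is the main technical result of the paper.

\begin{theorem}\label{thm:structure}
Let $n\geq8$. Let $\tau$ be a limit representation, and let $\pi$ be an irreducible subrepresentation of $\tau|_\Lambda$. At least one of the following holds.
\begin{enumerate}
\item $\beta(\pi)\leq\theta$.
\item $\pi$ is induced from a subgroup $H<\Lambda$ which is not Zariski dense.
\item There are $m\geq0$ and a vector $u\neq0$ such that $|\langle\pi(\gamma)u,u\rangle|\ll e^{-|\gamma|}$ for all $\gamma\in\Lambda_m$.
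\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:structure} implies the upper bound in \eqref{eq:main}]
By Proposition \ref{pro:reduction}, it suffices to bound $s(\Gamma,\pi)$ in each case. We use Lemma \ref{lem:poincare}(1) throughout.

In case (1), let $\delta'>\delta$ and $\theta'>\theta$. The Cauchy--Schwarz inequality and \eqref{eq:square} give
\[
 \Big(\sum_{\gamma\in\Gamma}|\langle\pi(\gamma)u,u\rangle|e^{-\frac{\delta'+\theta'}2|\gamma|}\Big)^2
 \leq\sum_{\gamma\in\Gamma}e^{-\delta'|\gamma|}\sum_{\gamma\in\Lambda}|\langle\pi(\gamma)u,u\rangle|^2e^{-\theta'|\gamma|}<\infty.
\]
So $s(\Gamma,\pi)\leq\frac{\delta+\theta}2<\frac\delta2+\frac n4$.

In case (2), there is a total set of vectors each of whose diagonal coefficients is supported on a conjugate of $H$. The intersection of such a conjugate with $\Gamma$ has critical exponent at most $\delta^\flat$. So $s(\Gamma,\pi)\leq\max(\rho,\delta^\flat)$.

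In case (3), the vectors $\pi(\gamma)u$ with $\gamma\in\Lambda$ form a total set. Since $\Lambda_m$ is normal in $\Lambda$, each of them satisfies the same estimate, with its own constant. So
\[
 s(\Gamma,\pi)\leq s(\Gamma\cap\Lambda_m,\pi)\leq\max(\rho,\delta-1).\qedhere
\]
\end{proof}

In Sections \ref{sec:PF}--\ref{sec:half} we fix $\tau$ and $\pi$ as in Theorem \ref{thm:structure}, acting on Hilbert spaces $\mathcal V\supset\HH$. We suppose that (1) and (2) both fail, and we prove (3). Put $b=\beta(\pi)>\theta$. By Proposition \ref{pro:spectrum}(1), $b$ is an integer at most $n-2$. It is an isolated point of the spectrum of $L^2(\Lambda;\HS(\pi))$, and hence the parameter of an eigenvalue.

\section{Positive eigenfunctions and restriction to congruence subgroups}\label{sec:PF}

\begin{lemma}\label{lem:PF}
Let $\alpha$ be an irreducible representation of a lattice $H<G$. Suppose that the bottom of the spectrum of $L^2(H;\HS(\alpha))$ is an eigenvalue. Then its eigenspace is spanned by a single function $F$, all of whose values are positive semidefinite. The ranges of the operators $F(x)$ span a dense subspace.
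\end{lemma}

\begin{proof}
Let $A,B\in L^2(H;\HS(\alpha))$ be nonzero, continuous and positive semidefinite valued. We claim that $\langle PA,B\rangle>0$. The kernel of $P$ is positive and $\tr(A(y)B(x))\geq0$. So if $\langle PA,B\rangle=0$, then $A(y)B(x)=0$ for all $x,y$. The ranges of $A$ and of $B$ would then span orthogonal nonzero invariant subspaces, contradicting irreducibility.

The eigenspace is closed under taking adjoints. Let $T$ be a self-adjoint element of it, and write $T=T_+-T_-$ and $|T|=T_++T_-$ pointwise. Then $|T|$ and $T$ have the same norm, and
\[
 \langle P|T|,|T|\rangle-\langle PT,T\rangle=4\langle PT_+,T_-\rangle.
\]
The left side is at most $0$, because $T$ maximizes the quadratic form of $P$. By the claim, $T_+=0$ or $T_-=0$. The claim also shows that two nonzero positive eigenfunctions cannot be orthogonal. So the eigenspace is one dimensional. The last assertion follows from irreducibility.
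\end{proof}

Let $F\in L^2(\Lambda;\HS(\pi))$ be the positive eigenfunction with parameter $b$. Let $\mathcal A_m$ be the commutant of $\pi(\Lambda_m)$. It is finite dimensional, because $\pi$ is irreducible and $\Lambda_m$ is normal of finite index. The group $\Lambda$ acts by conjugation on each $\mathcal A_m$, and on the $*$-algebra $\mathcal A=\bigcup_m\mathcal A_m$.

\begin{proposition}\label{pro:finite}
Each $F(x)$ commutes with $\mathcal A$, and $\mathcal A$ is finite dimensional.
\end{proposition}

\begin{proof}
Average $ZF(x)Z^*$ over the compact group of unitary elements $Z\in\mathcal A_m$. The result is a nonzero positive eigenfunction with parameter $b$, and its values commute with $\mathcal A_m$. It is $\Lambda$-equivariant because $\Lambda$ normalizes $\mathcal A_m$. By Lemma \ref{lem:PF}, it is a multiple of $F$. This proves the first assertion.

Choose $x$ with $F(x)\neq0$. As $F(x)$ is compact, it has a finite dimensional eigenspace, and $\mathcal A$ preserves this eigenspace. So $\HH$ contains a finite dimensional irreducible $\mathcal A$-submodule $W$. Let $\HH_W$ be the closed span of all submodules isomorphic to $W$. The group $\Lambda$ permutes the isotypic components of $\mathcal A$, and distinct components are orthogonal. Let $H$ be the stabilizer of $\HH_W$. By irreducibility,
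\begin{equation}\label{eq:induced}
 \HH=\bigoplus_{\gamma\in\Lambda/H}\pi(\gamma)\HH_W.
\end{equation}
Thus $\pi$ is induced from $H$. Since alternative (2) fails, $H$ is Zariski dense.

An element $\gamma\in\Lambda$ belongs to $H$ if and only if
\[
 \tr_W(\pi(\gamma)^{-1}Z\pi(\gamma))=\tr_W(Z)\qquad\text{for all }Z\in\mathcal A.
\]
For $Z\in\mathcal A_m$, this condition depends only on the coset $\gamma\Lambda_m$. So $H$ is closed in $\Lambda$ for the $\ell$-adic topology.

The closure of $H$ in $K_0$ is an infinite compact $\ell$-adic Lie group. Its Lie algebra is nonzero and is normalized by the Zariski dense group $H$. As $\mathfrak{so}_{n+1}$ is simple, the closure is open. Hence $H$ contains some $\Lambda_m$, and the sum \eqref{eq:induced} is finite. So $\mathcal A$ embeds in a finite sum of copies of $\End(W)$.
\end{proof}

Fix $m$ with $\mathcal A=\mathcal A_m$. Write the identity as a sum of orthogonal minimal projections of $\mathcal A$. We obtain decompositions
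\[
 \HH=\HH_1\oplus\dots\oplus\HH_N,\qquad F=F_1+\dots+F_N,
\]
where each $\HH_i$ is irreducible under $\Lambda_{m'}$ for \emph{every} $m'\geq m$. The function $F_i$ is a nonzero positive $\Lambda_m$-equivariant eigenfunction with values in the operators on $\HH_i$. By \eqref{eq:subgroup} and Lemma \ref{lem:PF}:
\begin{equation}\label{eq:unique}
 \text{for all $m'\geq m$, $F_i$ spans the $b$-eigenspace of $L^2(\Lambda_{m'};\HS(\HH_i))$.}
\end{equation}

\section{Hecke operators and pointwise decay}\label{sec:hecke}
Consider the subspaces $\tau(\gamma)\HH_i\subset\mathcal V$ with $\gamma\in\Lambda_S$. Each is invariant and irreducible under $\Lambda_{m'}$ for all large $m'$, since the groups $\gamma K_{m'}\gamma^{-1}$ form a basis of neighborhoods of the identity in $G_\ell$. Call two such subspaces \emph{equivalent} if they are isomorphic as representations of $\Lambda_{m'}$ for all large $m'$. This relation is preserved by $\Lambda_S$. By Schur's lemma applied to the orthogonal projection, two such subspaces which are not orthogonal are equivalent.

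\begin{lemma}\label{lem:commensurator}
For some $i$, the subspace $\tau(\gamma)\HH_i$ is equivalent to $\HH_i$ for all $\gamma\in\Lambda_S$.
\end{lemma}

\begin{proof}
View $F$ as a vector in $\mathcal I(\HS(\tau))$. By Proposition \ref{pro:spectrum}(2), it generates a nontempered representation of $G_\ell$. So its diagonal matrix coefficient is not compactly supported. This coefficient is locally constant, and at $\gamma\in\Lambda_S$ it equals
\[
 \langle F^\gamma,F\rangle=\sum_{i,j}\langle F_i^\gamma,F_j\rangle.
\]
The $(i,j)$ term vanishes if $\tau(\gamma)\HH_i$ is orthogonal to $\HH_j$. Hence, for some $i$ and $j$, the set of $\gamma$ for which $\tau(\gamma)\HH_i$ is equivalent to $\HH_j$ is unbounded in $G_\ell$.

This set is a coset of the stabilizer $L<\Lambda_S$ of the equivalence class of $\HH_i$. The group $L$ contains $\Lambda_m$, so its closure in $G_\ell$ is open and noncompact. The closure is therefore $G_\ell$. It follows that $\Lambda_S=L(\Lambda_S\cap K_m)=L$.
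\end{proof}

Renumber so that $i=1$, and rescale so that $\|F_1\|=1$. By Lemma \ref{lem:commensurator}, for each $\gamma\in\Lambda_S$ there is a unitary operator $V_\gamma$ on $\HH_1$ such that
\begin{equation}\label{eq:V}
 V_\gamma\tau(h)V_\gamma^{-1}=\tau(\gamma h\gamma^{-1})\quad\text{on }\HH_1
\end{equation}
for all $h\in\Lambda_{m'}$, with $m'$ large depending on $\gamma$. By Schur's lemma, $V_\gamma$ is unique up to a scalar. For $\gamma\in\Lambda_m$ we take $V_\gamma=\tau(\gamma)|_{\HH_1}$.

The function $x\mapsto V_\gamma F_1(\gamma^{-1}x)V_\gamma^{-1}$ is a positive eigenfunction with parameter $b$, and it is equivariant under some $\Lambda_{m'}$. It has norm $1$, because conjugate lattices have the same covolume. By \eqref{eq:unique},
\begin{equation}\label{eq:invariance}
 V_\gamma F_1(\gamma^{-1}x)V_\gamma^{-1}=F_1(x)\qquad\text{for all }\gamma\in\Lambda_S.
\end{equation}

\begin{proposition}\label{pro:pointwise}
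We have $\tr(F_1(x)F_1(y))=\varphi_b(d(x,y))$. Moreover, there is a unit vector $u\in\HH_1$ such that
\[
 |\langle\pi(\gamma)u,u\rangle|\ll e^{-\frac{n-1-b}2|\gamma|}\qquad\text{for all }\gamma\in\Lambda_m.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:invariance}, the continuous kernel $\tr(F_1(x)F_1(y))$ is invariant under $\Lambda_S$, which is dense in $G$. So it depends only on $d(x,y)$. It is an eigenfunction in $y$ with parameter $b$, and its value on the diagonal is $\|F_1\|^2=1$. Hence it is the spherical function.

Let $u$ be a unit eigenvector of $F_1(o)$ with eigenvalue $c>0$. Then $F_1(o)\geq c\,u\otimes\bar u$. For $\gamma\in\Lambda_m$, we get
\[
 c^2|\langle\pi(\gamma)u,u\rangle|^2\leq\tr(F_1(\gamma o)F_1(o))=\varphi_b(|\gamma|).
\]
Now use \eqref{eq:spherical}.
\end{proof}

If $b\leq n-3$, this is alternative (3) of Theorem \ref{thm:structure}. If $b=n-2$, it gives decay at the rate $\frac12$, which accounts for the statement made for $4\leq n\leq7$ in the introduction.

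\section{Exclusion of the parameter $n-2$}\label{sec:half}
We now assume $n\geq8$ and $b=n-2$, and we derive a contradiction. This will complete the proof of Theorem \ref{thm:structure}. The point is that the Hecke action on $F_1$ is the tensor square of a projective representation, so it decays twice as fast as property (T) alone would guarantee.

\subsection{The multiplicity space}
Let $\mathcal M$ be the space of bounded operators $A\colon\HH_1\to\mathcal V$ which commute with $\Lambda_{m'}$ for some $m'\geq m$. By Schur's lemma, the formula $B^*A=\langle A,B\rangle\,\mathrm{Id}$ defines an inner product on $\mathcal M$. By \eqref{eq:V},
\[
 \omega(\gamma)A=\tau(\gamma)AV_\gamma^{-1}
\]
defines a projective unitary representation of $\Lambda_S$ on $\mathcal M$.

Each vector of $\mathcal M$ is fixed by some $\Lambda_{m'}=\Lambda_S\cap K_{m'}$. So $\omega$ extends to a continuous projective representation of $G_\ell$ on the completion $\overline{\mathcal M}$, in which each line of $\mathcal M$ has an open stabilizer. By \eqref{eq:invariance},
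\begin{equation}\label{eq:equivariance}
 (AF_1B^*)^\gamma=(\omega(\gamma)A)\,F_1\,(\omega(\gamma)B)^*.
\end{equation}
Thus $A\otimes\bar B\mapsto AF_1B^*$ extends to a $G_\ell$-equivariant isometry from $\HS(\overline{\mathcal M})$ into the $b$-eigenspace of $\mathcal I(\HS(\tau))$. By Proposition \ref{pro:spectrum}(2),
\begin{equation}\label{eq:noinv}
 \HS(\overline{\mathcal M})\text{ has no nonzero $G_\ell$-invariant vector.}
\end{equation}
Let $\iota\in\mathcal M$ be the inclusion of $\HH_1$ in $\mathcal V$, and put $\kappa(g)=|\langle\omega(g)\iota,\iota\rangle|$.

\begin{lemma}\label{lem:decay}
We have $\kappa\in L^p(G_\ell)$ for every $p>n+2$.
\end{lemma}

\begin{proof}
Put $r=\lfloor\frac{n+1}2\rfloor$ and $t=\lfloor\frac{n-4}2\rfloor\geq2$. The lattice $\mathbb Z_\ell^{n+1}$ is the orthogonal sum of $r$ hyperbolic planes and, if $n$ is even, a line. Let $L'$ be the complement of the last plane, and put $V'=L'\otimes\mathbb Q_\ell$. Write $\xi_{\pm i}$ for the coordinates of $\xi\in V'$ in the $i$th plane, and $|\xi|$ for the supremum norm. The stabilizer of an isotropic line in the last plane has unipotent radical $U\cong V'$. Its Levi subgroup is $M=G_\ell\cap(\GL_1\times\SO(V'))$.

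\smallskip\noindent\emph{Step 1: a spectral measure.}
The center of $M$ contains an element $z$ which acts on $U$ as multiplication by $\ell^2$. The commutators of lifts of elements of $\omega(U)$ define a continuous bicharacter of $U$. It is given by a $\mathbb Q_\ell$-bilinear form, and it is invariant under $z$. So it is trivial, and $\omega|_U$ lifts to a unitary representation.

The lift is unique up to a character of $U$. Since $\ell^2-1$ is invertible on $U$, exactly one lift $\omega_U$ satisfies
\[
 \omega(z)\omega_U(v)\omega(z)^{-1}=\omega_U(zvz^{-1})\qquad(v\in U).
\]
By uniqueness, the same relation holds with $z$ replaced by any element of $M$. Let $E$ be the projection valued measure of $\omega_U$ on the dual group, which we identify with $V'$. It is $M$-equivariant.

If $A\in\overline{\mathcal M}$ is fixed by $\omega_U$, then $A\otimes\bar A$ is fixed by $U$, and hence by $G_\ell$. So $E(\{0\})=0$ by \eqref{eq:noinv}. For $A\in\mathcal M$, the measure $\|E(\cdot)A\|^2$ is invariant under a finite index subgroup of $\mathrm O(L')$. It is therefore bounded by a finite $\mathrm O(L')$-invariant measure $\nu_A$.

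\smallskip\noindent\emph{Step 2: invariant measures on spheres.}
Let $\nu$ be an $\mathrm O(L')$-invariant probability measure on a sphere $\{|\xi|=\ell^j\}$. We claim that, for all integers $w_1,\dots,w_t$,
\begin{equation}\label{eq:sphere}
 \nu\{|\xi_i|\leq\ell^{-w_i}|\xi|\text{ for }1\leq i\leq t\}\ll\ell^{-(w_1+\dots+w_t)}.
\end{equation}
By symmetry, the same then holds with $\xi_{-i}$ in place of $\xi_i$.

We may assume $j=0$. By Witt's theorem, the orbits on the unit sphere are the level sets of $Q$. The invariant measure on the level set $\{Q=c\}$ is the limit, as $R\to\infty$, of the normalized Haar measures on
\[
 Y_R=\{|\xi|=1:Q(\xi)\equiv c\bmod\ell^R\}.
\]
The Haar measure of $Y_R$ is $\gg\ell^{-R}$, as one sees by taking $\xi_1$ to be a unit and solving for $\xi_{-1}$.

The complement $L''$ of the first $t$ planes in $L'$ is unimodular of rank at least $3$. Uniformly in $c'$, the set $\{y\in L'':Q(y)\equiv c'\bmod\ell^R\}$ has measure $\ll\ell^{-R}$. Indeed, by Hensel's lemma the vectors with $|y|=\ell^{-e}$ contribute $\ll\ell^{-3e}\ell^{-(R-2e)}$. Fixing the coordinates in the first $t$ planes and using Fubini's theorem, we obtain \eqref{eq:sphere}.

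\smallskip\noindent\emph{Step 3: decay.}
By the Cartan decomposition, $G_\ell$ is the union of the double cosets $K_0aK_0$ with $a$ diagonal. Let $\mu_1\geq\dots\geq\mu_r\geq0$ be the absolute values of the valuations of $a$ on the $r$ planes. Each such tuple arises from at most two double cosets. Using the Weyl group, we arrange that $\mu_i$ belongs to the $i$th plane. Then $a\in M$ acts on the dual of $U$ as a scalar times an element $a'\in\SO(V')$. After possibly interchanging $\xi_i$ and $\xi_{-i}$, we have $|(a'\xi)_{\pm i}|=\ell^{\pm\mu_i}|\xi_{\pm i}|$.

Partition $V'\setminus\{0\}$ into the sets
\[
 S_{j,e}=\{|\xi|=\ell^j,\ |a'\xi|=\ell^{j+e}\},\qquad j\in\mathbb Z,\quad|e|\leq\mu_1.
\]
On $S_{j,e}$ we have $|\xi_i|\leq\ell^{e-\mu_i}|\xi|$. On $aS_{j,e}$ we have $|\xi_{-i}|\leq\ell^{-e-\mu_i}|\xi|$. For fixed $e$, the sets $aS_{j,e}$ lie in distinct spheres. Apply \eqref{eq:sphere} to both families and use the Cauchy--Schwarz inequality in $j$. The factors involving $e$ cancel, and for $A,B\in\mathcal M$ we get
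\begin{align*}
 |\langle\omega(a)A,B\rangle|&\leq\sum_{j,e}\nu_A(S_{j,e})^{1/2}\nu_B(aS_{j,e})^{1/2}\\
 &\ll_{A,B}(1+\mu_1)\,\ell^{-(\mu_1+\dots+\mu_t)}.
\end{align*}
The $K_0$-orbit of the line through $\iota$ is finite. So $\kappa$ satisfies the same bound on $K_0aK_0$.

\smallskip\noindent\emph{Step 4: integration.}
The volume of $K_0aK_0$ is $\ll\ell^{\sum_{i\leq r}(n+1-2i)\mu_i}$. The coefficients $n+1-2i$ are at most $n-1$, and those with $i>t$ add up to at most $6$. For $i>t$ we have $\mu_i\leq\frac12(\mu_1+\mu_2)$. Since $t\geq2$, it follows that
\[
 \sum_{i\leq r}(n+1-2i)\mu_i\leq(n+2)(\mu_1+\dots+\mu_t).
\]
Summing over the double cosets proves the lemma.
\end{proof}

\subsection{The contradiction}
Put $k=\lfloor\frac{n-2}2\rfloor$. Then
\[
 \tfrac n2\leq n-1-k\leq n-2,\qquad 4k>n+2,
\]
where the last inequality uses $n\geq8$. We regard $F_1$ as taking values in $\HS(\tau)$. By \eqref{eq:equivariance} and Proposition \ref{pro:pointwise},
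\[
 \tr(F_1^\gamma(x)F_1^{\gamma'}(y))=\kappa(\gamma'^{-1}\gamma)^2\,\varphi_{n-2}(d(x,y))\qquad(\gamma,\gamma'\in\Lambda_S).
\]
In particular, $F_1^\gamma(x)$ has constant norm. So we may define
\[
 \Phi=\sum_{h\in\Lambda/\Lambda_m}(F_1^h)^{\otimes k}\in L^2(\Lambda;\HS(\tau^{\otimes k})).
\]
For $\gamma\in\Lambda_S$ and $t>0$, the preceding formula gives
\begin{equation}\label{eq:factor}
 \langle P_t\Phi^\gamma,\Phi\rangle=c(\gamma)\int_{\Hn}p_t(o,y)\,\varphi_{n-2}(d(o,y))^k\,dy,
\end{equation}
where
\[
 c(g)=\sum_{h,h'\in\Lambda/\Lambda_m}\kappa(h'^{-1}gh)^{2k}.
\]
Note that $c(e)>0$.

Take $\gamma=e$ in \eqref{eq:factor}, multiply by $e^{t\lambda_\sigma}$ with $\sigma>\rho$, and integrate over $t\geq1$. By \eqref{eq:spherical} and \eqref{eq:green}, the result is comparable to
\[
 \int_0^\infty e^{(n-1-k-\sigma)R}\,dR,
\]
which is finite exactly when $\sigma>n-1-k$. So the largest parameter in the spectral support of $\Phi$ is $n-1-k$. This parameter is isolated by Proposition \ref{pro:spectrum}(1). Hence the projection $\Phi_0$ of $\Phi$ onto the corresponding eigenspace is nonzero.

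Since \eqref{eq:factor} holds for all $t$, the spectral measure of the pair $(\Phi^\gamma,\Phi)$ is $c(\gamma)/c(e)$ times that of $\Phi$. Therefore
\[
 \langle\Phi_0^\gamma,\Phi_0\rangle=\frac{c(\gamma)}{c(e)}\,\|\Phi_0\|^2.
\]
By density, this formula describes the diagonal coefficient of $\Phi_0$ on all of $G_\ell$. As $4k>n+2$, Lemma \ref{lem:decay} gives $c\in L^2(G_\ell)$. So $\Phi_0$ generates a tempered representation of $G_\ell$ \cite{CHH}. This contradicts Proposition \ref{pro:spectrum}(2).

Thus $b\leq n-3$, and Theorem \ref{thm:structure} follows from Proposition \ref{pro:pointwise}.\qed

\section{Lower bounds and proof of Theorem \ref{thm:main}}\label{sec:lower}
Let $\Gamma$ be as in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:lower}
Let $\phi\geq0$ be a pointwise limit on $\Gamma$ of diagonal coefficients of unit vectors $w_i$ in representations of groups $\Gamma/\Gamma_{\q_i}$, with $\q_i$ admissible. Suppose that, for every admissible $\q_0$, the infimum of
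\[
 \frac1{R^2}\sum_{j,j'=1}^R\phi(\gamma_j^{-1}\gamma_{j'})
\]
over all $R\geq1$ and $\gamma_1,\dots,\gamma_R\in\Gamma_{\q_0}$ is zero. Then $\sum_{\gamma\in\Gamma}\phi(\gamma)e^{-\sigma|\gamma|}<\infty$ for all $\sigma>\sigma(\Gamma)$.
\end{lemma}

\begin{proof}
Take $\sigma'\in(\sigma(\Gamma),\sigma)$, and let $\q_0$ be as in Definition \ref{def:sigma} for $\sigma'$. Write $w_i=w_i'+w_i''$, where $w_i'$ is the projection onto the $\Gamma_{\q_0}$-fixed vectors. For any $\gamma_1,\dots,\gamma_R\in\Gamma_{\q_0}$, we have $\|w_i'\|\leq\|\frac1R\sum_j\gamma_jw_i\|$. So the hypothesis gives $\|w_i'\|\to0$, and $\phi$ is the limit of the coefficients of the $w_i''$.

The vector $w_i''$ lies in a representation $\alpha_i$ of $\Gamma/\Gamma_{\q_i}$ with no $\Gamma_{\q_0}$-fixed vector. Consider an eigenfunction in $L^2(\Gamma;\alpha_i)$ with parameter greater than $\sigma'$. Its coordinates are $\Gamma_{\q_0}$-invariant, so its values are $\Gamma_{\q_0}$-fixed, and it vanishes. The spectrum below $\rho^2$ is discrete, so $s(\Gamma,\alpha_i)\leq\sigma'$. Now apply Lemma \ref{lem:poincare}(2).
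\end{proof}

\begin{proposition}\label{pro:lower}
We have $\sigma(\Gamma)\geq\max(\delta^\flat,\delta-1)$.
\end{proposition}

\begin{proof}
Let $H<\Gamma$ be a subgroup which is not Zariski dense. Enlarging it, we may assume that $H=\Gamma\cap\mathbf H$ for a proper algebraic $\KK$-subgroup $\mathbf H$. If $\gamma\in\Gamma\setminus H$, then some polynomial over $\OO$ vanishes on $\mathbf H$ but not at $\gamma$. So $\gamma\notin H\Gamma_\q$ whenever $\q$ does not divide its value at $\gamma$. Thus $\mathbf 1_H$ is a pointwise limit of the functions $\mathbf 1_{H\Gamma_\q}$, which are diagonal coefficients of the representations $\ell^2(\Gamma/H\Gamma_\q)$. Each $\Gamma_{\q_0}$ is Zariski dense, so it meets infinitely many cosets of $H$. Lemma \ref{lem:lower} applies and gives $\delta_H\leq\sigma(\Gamma)$.

For the second bound, view $\OO^{n+1}$ as a lattice in $V_\infty=\OO^{n+1}\otimes_{\mathbb Z}\mathbb R$. Give $V_\infty$ the Euclidean norm defined by the majorant of $Q$ attached to $o$ at the indefinite place, and by the definite conjugates of $Q$, up to sign, at the other places. Put $g(v)=e^{-\|v\|^2}$. For positive integers $q$ prime to $\lf$, define $w_q\in\ell^2((\OO/q\OO)^{n+1})$ by
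\[
 w_q(a)=\sum_{v\equiv a\bmod q}g(v/\sqrt q).
\]
Then
\[
 \langle\gamma w_q,w_q\rangle=\sum_{v,y\in\OO^{n+1}}g\Big(\frac{\gamma^{-1}v}{\sqrt q}\Big)\,g\Big(\frac v{\sqrt q}+\sqrt q\,y\Big).
\]
As $q\to\infty$, the terms with $y\neq0$ are negligible, and the terms with $y=0$ form a Riemann sum. The singular values of $\gamma$ on $V_\infty$ are $e^{|\gamma|}$, $e^{-|\gamma|}$ and $1,\dots,1$. Hence
\[
 \frac{\langle\gamma w_q,w_q\rangle}{\|w_q\|^2}\longrightarrow\frac{\int g(\gamma^{-1}v)g(v)\,dv}{\int g(v)^2\,dv}=\frac1{\cosh|\gamma|}.
\]
This function is positive and tends to zero at infinity, so Lemma \ref{lem:lower} applies. It shows that $\sum_{\gamma\in\Gamma}e^{-(\sigma+1)|\gamma|}<\infty$ for all $\sigma>\sigma(\Gamma)$. Thus $\delta-1\leq\sigma(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound in \eqref{eq:main} is Proposition \ref{pro:lower}. The upper bound was deduced from Theorem \ref{thm:structure} in Section \ref{sec:limit}. If $\delta\geq\frac n2+2$, then $\frac\delta2+\frac n4\leq\delta-1$, so the two bounds agree.
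\end{proof}

\end{document}
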